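\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\let\Im\relax\let\Re\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\E}{\mathscr E}
\newcommand{\M}{\mathscr M}
\newcommand{\est}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Completeness of resonant states and generic uniqueness\\ of the speed and the source in thermoacoustic tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that one boundary measurement of an acoustic wave generically determines both the sound speed and the initial pressure. This question leads to an interior transmission problem in which nothing is known about the contrast. In odd dimension $d\ge3$, for every nonzero source in a ball, we obtain uniqueness for a residual set of smooth speeds equal to one outside the ball. The competing speed and source are not assumed smooth, generic, or close to the true ones. The main step is a completeness theorem for resonant states. It holds for every bounded medium which is radial in a thin boundary layer and has a jump of finite order at the boundary, and it follows for generic smooth media. We then show that a continuous family of transmission eigenfunctions can be complete only if the two media coincide.
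\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study the recovery of a medium and of a source from a single wave. We first describe the problem. Let $d\ge3$ be odd, let $B$ be the open unit ball of $\R^d$ and let $S=\partial B$. An \emph{index} is a real function $n\in L^\infty(\R^d)$ such that $\inf n>0$ and $n=1$ outside $B$. The sound speed is $n^{-1/2}$. A \emph{source} is a function $f\in L^2(B)$, extended by zero. The pressure solves
\begin{equation}\label{wave}
\left\{\begin{array}{l}
n\,\partial_t^2U-\Delta U=0\ \text{ in }\R\times\R^d,\\
U_{|t=0}=f,\quad \partial_tU_{|t=0}=0,
\end{array}\right.
\end{equation}
and one measures $\M(n,f)=U_{|(0,\infty)\times S}$. This is the model of thermoacoustic and photoacoustic tomography. The source is the image to be reconstructed, but the speed inside the body is unknown as well. Does $\M(n,f)$ determine both?

If $n$ is known then $f$ is determined, see \cite{SU09}. If $f$ is known then $n$ is determined under geometric conditions \cite{SU13a}. When both are unknown the linearized problem is unstable \cite{SU13b}, and uniqueness is a long-standing open problem. Finch and Hickmann \cite{FH13} related it to the interior transmission problem
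\begin{equation}\label{itp}
\left\{\begin{array}{l}
\Delta w_1+k^2n_1w_1=0\ \text{ in }B,\\
\Delta w_2+k^2n_2w_2=0\ \text{ in }B,\\
w_1=w_2,\quad\partial_rw_1=\partial_rw_2\ \text{ on }S.
\end{array}\right.
\end{equation}
If $\M(n_1,f_1)=\M(n_2,f_2)$, the Fourier transforms in time of the two waves solve \eqref{itp} for every $k>0$. This is impossible for nonzero sources if the transmission eigenvalues form a discrete set.

The spectral theory of \eqref{itp} is well developed when the contrast $n_1-n_2$ has a sign near the boundary. For a homogeneous background, discreteness was proved by Sylvester \cite{Sy12} and Robbiano \cite{Ro13}. Robbiano also proved that the generalized eigenfunctions are complete, by the method of Agmon \cite{Ag65}. Later work gave Weyl laws, eigenvalue-free regions and weaker smoothness assumptions, see \cite{Vo18,NN21}. In the imaging problem, however, $n_2$ is an arbitrary competitor. The contrast may change sign, and it may vanish near the boundary. The survey of Cakoni and Vogelius \cite{CV26} lists the spectrum of \eqref{itp} without any condition on the contrast as an open problem, and points out its connection with photoacoustic tomography.

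For this reason the known uniqueness theorems in $\R^3$ restrict the unknowns. Radial speeds are treated in \cite{FH13}. Liu and Uhlmann \cite{LU15}, Knox and Moradifam \cite{KM20}, Kian and Uhlmann \cite{KU25}, and Kian and Liu \cite{KL25} assume a special structure (harmonic, independent of one variable, piecewise constant) or a monotonicity relation between the two speeds. The closest results in spirit are those of Feizmohammadi \cite{Fe25} in dimension one, and of Feizmohammadi and Krupchyk \cite{FK25}, who prove generic uniqueness theorems for passive measurements on compact manifolds. They use the eigenvalues and eigenfunctions excited by the source. In $\R^d$ the spectrum is continuous and has infinite multiplicity, and the source excites only one direction at each frequency.

Here we prove uniqueness for a generic index against all competitors (see Theorem~\ref{th:main}). We do not try to prove discreteness for \eqref{itp}. We carry Robbiano's completeness theorem over from transmission eigenfunctions to the resonant states of the single medium $n_1$ (see Theorems~\ref{th:complete} and~\ref{th:generic}). By analytic continuation in $k$, the family $w_1(k)$ generated by one source then spans a dense subspace of $H^2(B)$. We show that this forces $n_1=n_2$ (see Theorem~\ref{th:criterion}).

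Completeness of resonant states, or quasinormal modes, is of independent interest, since it underlies modal expansions for open resonators. It has been obtained by separation of variables for one-dimensional and for spherically symmetric media \cite{LLY94,LLP99}. For strictly convex transparent obstacles the distribution of the resonances near the real axis is described in \cite{CPV01}. We know of no earlier completeness theorem in $\R^3$ that allows an arbitrary interior.

\subsection{Results}

We say that $(n,f)$ is \emph{determined by its measurement} if, for every index $\tilde n$ and every source $\tilde f$,
\[
\M(\tilde n,\tilde f)=\M(n,f)\quad\Longrightarrow\quad \tilde n=n\ \text{ and }\ \tilde f=f .
\]
The meaning of the trace $\M(n,f)$ for $f\in L^2$ is recalled in Section~\ref{sub:proofs}. Let $\X$ be the set of indices which belong to $C^\infty(\R^d)$, with the $C^\infty$ topology. It is an open subset of an affine Fr\'echet space, hence a Baire space. A subset is \emph{residual} if it contains a countable intersection of dense open sets.

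\begin{theorem}\label{th:main}
\emph{(i)} Let $f\ne0$ be any source. For all $n$ in a residual subset of $\X$, the pair $(n,f)$ is determined by its measurement.

\emph{(ii)} For all $n$ in a residual subset of $\X$, the pair $(n,f)$ is determined by its measurement for every $f$ outside a countable union of closed hyperplanes of $L^2(B)$.
\end{theorem}

\begin{remark}
The competitor $\tilde n$ is only bounded and measurable. There is no nontrapping assumption on either medium, and no sign condition on $f$ or on $n-\tilde n$.
\end{remark}

The exceptional sets are described in terms of resonances. The resolvent $(-\Delta-k^2n)^{-1}$, defined for $\Im k>0$ and restricted to $B$, extends meromorphically to $\C$ as a family of operators
\[
R_n(k):L^2(B)\to H^2(B),
\]
see Appendix~\ref{app}. Its poles lie in $\Im k<0$ and are called the \emph{resonances}. A \emph{resonant state} is a function in the range of a coefficient of the singular part of $R_n$ at a pole. We say that the resonant states are \emph{complete} if they span a dense subspace of $H^2(B)$. A resonance is \emph{simple} if it is a pole of order one with a residue of rank one. The residue is then $\psi\mapsto(\int_B\psi u)\,u$ for some resonant state $u$.

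We say that an index $n$ has a \emph{radial layer} if there are $\delta\in(0,1/2]$, an integer $m\ge0$ and a continuous function $a$ on $[1-\delta,1]$, with $a(1)\neq0$, such that
\begin{equation}\label{layer}
n(x)=1+a(|x|)(1-|x|)^m\quad\text{for }1-\delta<|x|<1 .
\end{equation}
Nothing is required for $|x|\le1-\delta$. For example, $n$ has a radial layer if, in $B$, it is equal near $S$ to a constant different from $1$.

\begin{theorem}\label{th:complete}
If $n$ has a radial layer, its resonant states are complete.
\end{theorem}

\begin{theorem}\label{th:generic}
For all $n$ in a residual subset of $\X$, every resonance is simple and the resonant states are complete.
\end{theorem}

We say that $f$ \emph{excites all the resonances} of $n$ if every resonant state is a finite linear combination of coefficients of the singular parts of the function $k\mapsto R_n(k)(nf)$. If the resonances are simple, with states $u_j$, this holds as soon as
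\begin{equation}\label{excite}
\int_Bnfu_j\,dx\ne0\quad\text{for all }j .
\end{equation}

\begin{theorem}\label{th:criterion}
Let $n$ be an index whose resonant states are complete, and let $f$ excite all the resonances of $n$. Then $(n,f)$ is determined by its measurement.
\end{theorem}

For media with a radial layer, uniqueness is also generic in the sense of measure. It is enough to perturb the index in an arbitrarily small ball.

\begin{theorem}\label{th:as}
Let $n_0$ have a radial layer, let $f\neq0$ be a source, and let $B_0$ be an open ball with $\overline{B_0}\subset B$. Let $\Y$ be a separable real Banach space, continuously embedded in $L^\infty(B_0)$, which contains $C_c^\infty(B_0)$. Consider the set of $\beta\in\Y$ such that $n_0+\beta$ is an index and $(n_0+\beta,f)$ is not determined by its measurement. This set is meagre, and it is negligible for every Gaussian measure with support $\Y$.
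\end{theorem}

\begin{remark}
We do not prove uniqueness for all pairs $(n,f)$ with $f\ne0$. For instance $n\equiv1$ has no resonance, and our results say nothing about it. The spherical shape of $B$ is used in Section~\ref{sec:res}, and the parity of $d$ is used to continue the resolvent to $\C$. We obtain no stability estimate.
\end{remark}

\subsection{Outline}

In Section~\ref{sec:res} we prove that, for an index with a radial layer, the resolvent applied to interior data is bounded on almost every ray of the lower half-plane. On such a ray the interior of the medium has an exponentially small effect on the boundary, so the problem reduces to a scalar function for each spherical harmonic. In the lower half-plane the outgoing solution can be close to the interior free solution. The quantity to bound from below is then the difference of two interior Dirichlet-to-Neumann maps. This is the ellipticity of the interior transmission problem, as in \cite{Ro13}.

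In Section~\ref{sec:spec} we deduce Theorem~\ref{th:complete} from the Phragm\'en--Lindel\"of principle, as in \cite{Ag65,Ro13}. We then perturb the index to make the resonances simple and excited, and we prove Theorem~\ref{th:generic}. The argument for simplicity is adapted from Klopp and Zworski \cite{KZ95}. Baire category arguments were used for the counting function of resonances in \cite{CH05}.

In Section~\ref{sec:uniq} we prove the rigidity of complete families of transmission eigenfunctions, and then Theorems~\ref{th:criterion}, \ref{th:main} and~\ref{th:as}. Appendix~\ref{app} collects the standard facts on the resolvent that we use.

\section{Estimate on the resolvent}\label{sec:res}

In this section $n$ satisfies \eqref{layer}. We denote by $n^\flat$ the radial index which equals $n$ for $1-\delta<|x|<1$ and equals $1$ elsewhere. We denote by $n_S>0$ the limit of $n$ at $S$ from the inside. Our aim is the following estimate.

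\begin{proposition}\label{prop:rays}
For almost every $\alpha\in(-\pi,0)$ the following holds. For every $\delta'\in(0,\delta]$ there is $C>0$ such that
\[
\|R_n(k)\psi\|_{H^2(B)}\le C\|\psi\|_{L^2(B)}
\]
whenever $\psi$ is supported in $\{|x|\le1-\delta'\}$ and $k=\tau e^{i\alpha}$, with $\tau\ge C$, is not a resonance.
\end{proposition}

We fix $\eps>0$ and work in the sector
\[
\Sigma_\eps=\{k\in\C,\ |k|\ge1,\ -\pi+\eps\le\arg k\le-\eps\}.
\]
There $-k^2=|k|^2e^{i\theta}$ with $|\theta|\le\pi-2\eps$. For an integer $l\ge0$ and a constant $b>0$ we set
\[
\nu=l+d/2-1,\qquad \rho=\nu+|k|,\qquad \omega_b=(\nu^2-bk^2)^{1/2},
\]
with the principal square root. On $\Sigma_\eps$ we have
\begin{equation}\label{omega}
c\rho\le\Re\omega_b\le|\omega_b|\le C\rho .
\end{equation}
Constants may depend on $\eps$ and $n$, but not on $k$ or $l$. The notation $o(\cdot)$ refers to $|k|\to\infty$ in $\Sigma_\eps$, \emph{uniformly in $l$}.

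\subsection{Radial solutions}

Let $\Theta$ be a spherical harmonic of degree $l$, and put $r=|x|=e^t$. For a radial index with value $b(t)$ at $r=e^t$, the function $r^{1-d/2}Y(\log r)\Theta$ solves the Helmholtz equation if and only if
\begin{equation}\label{ode}
Y''=QY,\qquad Q(t)=\nu^2-k^2e^{2t}b(t).
\end{equation}

\begin{lemma}\label{lem:ode}
Let $b$ be measurable on $(-\infty,0)$, bounded above and below by positive constants, with a limit $b_0$ at $0$. Let $k\in\Sigma_\eps$, and let $Y\not\equiv0$ solve \eqref{ode} with $Y$ and $Y'$ in $O(e^{\nu t})$ at $-\infty$. Then $Y(0)\ne0$. If we normalize $Y(0)=1$, then
\begin{equation}\label{agmon}
\int_{-\infty}^{-s}\big(|Y'|^2+(\nu^2+|k|^2e^{2t})|Y|^2\big)dt\le C\rho\,e^{-c\rho s},\qquad0\le s\le1 .
\end{equation}
Moreover, uniformly for $s$ in a bounded subset of $[0,\infty)$,
\begin{equation}\label{wkb}
Y(-s/\rho)=e^{-\omega_{b_0}s/\rho}+o(1),\qquad Y'(0)=\omega_{b_0}+o(\rho).
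\end{equation}
Similarly, the Hankel function $H^{(2)}_\nu$ does not vanish on $\Sigma_\eps$, and
\begin{equation}\label{hankel}
k\,H^{(2)\prime}_\nu(k)/H^{(2)}_\nu(k)=-\omega_1+o(\rho).
\end{equation}
\end{lemma}

\begin{proof}
Set $W=\nu^2+|k|^2e^{2t}b$ and $E(t)=\int_{-\infty}^t(|Y'|^2+W|Y|^2)$. We have $|Q|\le W$ and $\Re(e^{-i\theta/2}Q)=\cos(\theta/2)W$. Multiplying \eqref{ode} by $e^{-i\theta/2}\overline Y$ and integrating, we obtain
\begin{equation}\label{energy}
\cos(\theta/2)E(t)=\Re\big(e^{-i\theta/2}Y'(t)\overline{Y(t)}\big)\le|Y'(t)||Y(t)|\le\frac{E'(t)}{2\sqrt{W(t)}} .
\end{equation}
Since $\cos(\theta/2)\ge\sin\eps$ and $E(0)>0$, we have $Y(0)\neq0$. On $[-1,0]$ the function $W$ is comparable to $\rho^2$. Thus \eqref{energy} gives $E(-s)\le E(0)e^{-c\rho s}$ for $0\le s\le1$. The trace inequality on $[-1/\rho,0]$ and the equation give
\[
|Y'(0)|^2\le C\int_{-1/\rho}^0\big(\rho|Y'|^2+\rho^{-1}|Y''|^2\big)\le C\rho E(0).
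\]
With \eqref{energy} at $t=0$ and $Y(0)=1$, this gives $E(0)\le C\rho$, and \eqref{agmon} follows.

To prove \eqref{wkb}, take any sequence $(k_j,l_j)$ with $|k_j|\to\infty$. Passing to a subsequence, we may assume that $\omega_{b_0}/\rho\to z$, and $\Re z>0$ by \eqref{omega}. By \eqref{agmon} the functions $y_j(s)=Y(-s/\rho)$ are bounded in $H^1(0,\rho)$. They solve $y_j''=(z^2+o(1))y_j$ on bounded intervals, with $y_j(0)=1$. So a subsequence converges in $C^1_{\rm loc}([0,\infty))$ to a square integrable solution of $y''=z^2y$ with $y(0)=1$. This solution is $e^{-zs}$, which proves \eqref{wkb}.

For $\Im k<0$ the function $H_\nu^{(2)}(ke^t)$ solves \eqref{ode} with $b=1$ and decays superexponentially as $t\to+\infty$. The same argument on $[0,\infty)$, with $E(t)=\int_t^\infty(|Y'|^2+W|Y|^2)$, gives the last statement.
\end{proof}

Let $Y$ be the normalized solution of Lemma~\ref{lem:ode} for the index $n^\flat$. Let $Y_0(t)=J_\nu(ke^t)/J_\nu(k)$ be the one for the index $1$. We define
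\[
D_l(k)=Y'(0)-Y_0'(0),\qquad A_l(k)=Y'(0)-k\frac{H_\nu^{(2)\prime}(k)}{H_\nu^{(2)}(k)} .
\]
These functions are holomorphic for $\Im k<0$. The zeros of $D_l$ would be transmission eigenvalues for the pair $(n^\flat,1)$.

\begin{lemma}\label{lem:D}
With $\omega=\omega_1+\omega_{n_S}$, we have
\[
A_l=\omega\,(1+o(1)),\qquad D_l=-a(1)\,m!\,k^2\omega^{-m-1}(1+o(1)).
\]
\end{lemma}

\begin{proof}
The first formula follows from \eqref{wkb} and \eqref{hankel}, because $|\omega|\ge c\rho$. For the second, we integrate the derivative of the Wronskian of $Y$ and $Y_0$ and obtain
\[
D_l=-k^2\int_{\log(1-\delta)}^0a(e^t)(1-e^t)^me^{2t}\,Y(t)Y_0(t)\,dt .
\]
Put $t=-s/\rho$. By \eqref{agmon}, the integral of $|YY_0|(-s/\rho)$ over $s_0\le s\le\rho$ is at most $Ce^{-cs_0}$. We may therefore use \eqref{wkb} under the integral sign, and we find
\[
D_l=-k^2\rho^{-m-1}\Big(a(1)\int_0^\infty s^me^{-\omega s/\rho}ds+o(1)\Big).
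\]
The last integral is $m!\,(\rho/\omega)^{m+1}$, and its modulus is bounded from below.
\end{proof}

\subsection{Estimate on the boundary}

The outgoing condition involves $H^{(1)}_\nu=2J_\nu-H^{(2)}_\nu$. We need to bound
\[
M_l(k)=\frac{H^{(1)}_\nu(k)}{Y'(0)H^{(1)}_\nu(k)-kH^{(1)\prime}_\nu(k)} .
\]

\begin{lemma}\label{lem:M}
For almost every $\alpha\in(-\pi,0)$ there is $C>0$ such that, for all $l\geq0$ and all $k=\tau e^{i\alpha}$ with $\tau\ge C$, the denominator of $M_l(k)$ is not zero and $|M_l(k)|\le C\rho^{m+3}$.
\end{lemma}

\begin{proof}
It is enough to treat $\alpha\in[-\pi+\eps,-\eps]$. Set
\[
X_l=2J_\nu(k)/H^{(2)}_\nu(k),\qquad\sigma_l=D_l/A_l,\qquad Z_l=X_l\sigma_l .
\]
The numerator of $M_l$ is $H_\nu^{(2)}(X_l-1)$. The denominator is $2J_\nu D_l-H^{(2)}_\nu A_l=H^{(2)}_\nu A_l(Z_l-1)$. Hence
\begin{equation}\label{Mformula}
M_l=\frac1{A_l}\,\frac{1-Z_l/\sigma_l}{1-Z_l}=\frac1{A_l}\Big(\frac1{\sigma_l}+\frac{1-1/\sigma_l}{1-Z_l}\Big).
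\end{equation}
By Lemma~\ref{lem:D}, for $|k|$ large we have $|A_l|\ge c\rho$ and $|\sigma_l|\ge c\rho^{-m-2}$. It remains to prove that $|1-Z_l|\ge c\rho^{-2}$ far out on almost every ray.

By \eqref{wkb} and \eqref{hankel}, $k\partial_k\log X_l=2\omega_1+o(\rho)$. We also have $k\partial_k\log\sigma_l=O(1)$. Indeed this is true for the explicit factor $k^2\omega^{-m-2}$, by \eqref{omega}. For the factor $1+o(1)$ it follows from Cauchy's estimate, since Lemma~\ref{lem:D} holds in $\Sigma_{\eps/2}$.

Write $k=e^\zeta$ and consider the rectangles
\[
\mathcal R_j=\{j\le\Re\zeta\le j+1,\ -\pi+\eps\le\Im\zeta\le-\eps\},
\]
where $j\ge j_0$ is an integer and $j_0$ is large and independent of $l$. On $\mathcal R_j$ the function $Z_l$ has no zero, and $\rho$ is comparable to $\rho_{l,j}=\nu+e^j$. A branch $\Phi$ of $\log Z_l$ satisfies $\Phi'=2\omega_1+o(\rho)$, so that
\[
c\rho_{l,j}\le\Re\Phi'\le|\Phi'|\le C\rho_{l,j}.
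\]
Since $\mathcal R_j$ is convex, integration along segments gives
\[
c\rho_{l,j}|\zeta-\zeta'|\le|\Phi(\zeta)-\Phi(\zeta')|\le C\rho_{l,j}|\zeta-\zeta'|,\qquad\zeta,\zeta'\in\mathcal R_j .
\]
Let $\mathcal B_{l,j}$ be the subset of $\mathcal R_j$ where $|1-Z_l|\le\rho_{l,j}^{-2}$. On this set $\Phi$ is within $2\rho_{l,j}^{-2}$ of a point of $2\pi i\Z$. By the upper bound, at most $C\rho_{l,j}$ such points occur. By the lower bound, each of them contributes a set of diameter at most $C\rho_{l,j}^{-3}$. So the projection of $\mathcal B_{l,j}$ on the imaginary axis has measure at most $C\rho_{l,j}^{-2}$. Now
\[
\sum_{j\ge j_0}\sum_{l\ge0}\rho_{l,j}^{-2}\le C\sum_{j\geq j_0}e^{-j}<\infty .
\]
By the Borel--Cantelli lemma, almost every line $\Im\zeta=\alpha$ meets only finitely many of the sets $\mathcal B_{l,j}$. On such a line $|1-Z_l|\ge c\rho^{-2}$ for all $l$ as soon as $|k|$ is large. We conclude with \eqref{Mformula}.
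\end{proof}

\subsection{Estimate in the ball}

\begin{proof}[Proof of Proposition~\ref{prop:rays}]
Let $\alpha$ be given by Lemma~\ref{lem:M}, and let $u=R_n(k)\psi$. We write $\|\cdot\|$ for the norm of $L^2(B)$. We have
\[
(-\Delta-k^2n^\flat)u=g,\qquad g=\psi+k^2(n-n^\flat)u,
\]
and $g$ is supported in $\{|x|\le1-\delta'\}$. Let $\Theta$ be a spherical harmonic of degree $l$ with norm one in $L^2(S)$, and let $\varphi=r^{1-d/2}Y(\log r)\Theta$. By \eqref{agmon},
\[
\int_{|x|\le1-\delta'}|\varphi|^2dx=\int_{-\infty}^{\log(1-\delta')}|Y|^2e^{2t}dt\le Ce^{-c\rho}.
\]
The outgoing extension of $u$ satisfies $\int_Su(r\,\cdot)\Theta=\gamma\,r^{1-d/2}H^{(1)}_\nu(kr)$ for $r\ge1$, with some constant $\gamma$. Green's formula gives
\[
\int_B\varphi g\,dx=\int_S(u\,\partial_r\varphi-\varphi\,\partial_ru)=\gamma\big(Y'(0)H^{(1)}_\nu(k)-kH^{(1)\prime}_\nu(k)\big).
\]
Therefore
\[
\Big|\int_Su\,\Theta\Big|=|M_l(k)|\,\Big|\int_B\varphi g\,dx\Big|\le C\rho^{m+3}e^{-c\rho}\big(\|\psi\|+|k|^2\|u\|\big).
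\]
This bounds the $L^2(S)$ norm of the component of degree $l$ of $u_{|S}$. Summing over $l$, with a smaller $c>0$ we obtain
\begin{equation}\label{trace}
\|u_{|S}\|_{H^{3/2}(S)}\le Ce^{-c|k|}\big(\|\psi\|+\|u\|\big).
\end{equation}

Let $P_D$ be the Dirichlet realization of $-n^{-1}\Delta$ in $B$. It is self-adjoint and positive on $L^2(B,n\,dx)$, with domain $H^2(B)\cap H^1_0(B)$. By the spectral theorem, $(1+P_D)(P_D-k^2)^{-1}$ is bounded uniformly for $k\in\Sigma_\eps$. Subtracting from $u$ an $H^2$ extension of its trace, we deduce
\[
\|u\|_{H^2(B)}\le C\big(\|\psi\|+|k|^2\|u_{|S}\|_{H^{3/2}(S)}\big).
\]
We insert \eqref{trace}. For $|k|$ large, the term containing $\|u\|$ is absorbed by the left-hand side.
\end{proof}

\section{Spectral results}\label{sec:spec}

\subsection{Completeness}

\begin{proof}[Proof of Theorem~\ref{th:complete}]
Let $\ell$ be a continuous linear form on $H^2(B)$ which vanishes on all the resonant states. We must show that $\ell=0$. For $\psi\in C_c^\infty(B)$, the function
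\[
F(k)=\ell(R_n(k)\psi)
\]
has no pole, so it is entire. By Lemma~\ref{lem:det} it is a quotient of two entire functions of finite order. Hence it has finite order.

The function $F$ is bounded on every ray of the open upper half-plane, by \eqref{physical}. It is bounded on almost every ray of the lower half-plane, by Proposition~\ref{prop:rays} and continuity. So finitely many rays on which $F$ is bounded cut the plane into sectors of arbitrarily small opening. By the Phragm\'en--Lindel\"of principle $F$ is bounded, and therefore constant. Since $F(i\tau)\to0$ as $\tau\to+\infty$, by \eqref{physical}, we have $F=0$. By density, $\ell$ vanishes on the range of $R_n(i\tau)$ for every $\tau>0$.

This range contains every $u\in H^2(B)$ which extends to a function of $H^2(\R^d)$ satisfying $(\Delta-\tau^2)u=0$ outside $B$. In particular it contains $H^2_0(B)$. Thus $\ell$ depends only on the Cauchy data $(u,\partial_ru)_{|S}\in H^{3/2}(S)\times H^{1/2}(S)$. If $\Theta$ is a spherical harmonic of degree $l$, then $\ell$ vanishes on the Cauchy data
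\[
(\Theta,\,N_l(\tau)\Theta),\qquad N_l(\tau)=1-d/2+\tau K_\nu'(\tau)/K_\nu(\tau),
\]
where $K_\nu$ is the modified Bessel function. The function $N_l$ tends to $-\infty$ as $\tau\to\infty$, so it is not constant. It follows that $\ell$ vanishes on $(\Theta,0)$ and on $(0,\Theta)$. These data span a dense subspace, so $\ell=0$.
\end{proof}

\subsection{Perturbation of the resonances}

We begin with a uniqueness statement for the source.

\begin{lemma}\label{lem:source}
Let $n$ be an index, $f$ a source and $u(k)=R_n(k)(nf)$. Assume one of the following:
\begin{itemize}
\item[\emph{(a)}] $u(k)\in H^2_0(B)$ for all $k>0$;
\item[\emph{(b)}] $u(k)=u(-k)$ on a nonempty open subset of $B$, for all $k>0$.
\end{itemize}
Then $f=0$.
\end{lemma}

\begin{proof}
Assume (a). Let $\phi$ be an eigenfunction of the Dirichlet realization of $-n^{-1}\Delta$ in $B$, with eigenvalue $k^2$. Then
\[
\int_Bnf\phi=\int_B\phi\,(-\Delta-k^2n)u(k)=0.
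\]
These eigenfunctions form a basis, so $f=0$.

Assume (b). The extension of $u(k)-u(-k)$ to $\R^d$ solves $(\Delta+k^2n)w=0$, so it vanishes by unique continuation. Outside $B$ the function $u(k)$ is then both outgoing and incoming. Hence it is zero there, and (a) holds.
\end{proof}

\begin{proposition}\label{prop:pert}
Let $B_0\subset B$ be an open ball. Let $\Y$ be a real Fr\'echet space, continuously embedded in $L^\infty(B)$, which contains $C_c^\infty(B_0)$. Let $n_0$ be an index and let $\mathscr O$ be the open subset of $n_0+\Y$ formed by the indices. Let $f\neq0$ be a source and let $T>0$. Then there is a dense open subset of $\mathscr O$ on which all the resonances with $|k|\le T$ are simple and their states $u$ satisfy $\int_Bnfu\ne0$.
\end{proposition}

\begin{proof}
It is enough to show that every nonempty open set $\mathscr U\subset\mathscr O$ contains a nonempty open set on which the conclusion holds. We shrink $\mathscr U$ finitely many times.

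\smallskip\noindent\emph{Step 1. Reduction to a single pole.}
Let $\mathcal D(k,n)$ be the function of Lemma~\ref{lem:det}. We may assume that, for some $T'>T$, it has no zero with $|k|=T'$ and $n\in\mathscr U$, and that the number of its zeros in $|k|<T'$, counted with multiplicity, is constant. Choose a point of $\mathscr U$ where the number of distinct zeros is maximal. Near this point no zero can split, by Rouch\'e's theorem. So each zero $\kappa(n)\neq0$ has constant multiplicity. It is given by a contour integral, and it is an analytic function of $n$.

It suffices to treat one such zero. The Laurent coefficients of $R_n$ at $\kappa(n)$ are also given by contour integrals and are analytic in $n$. Thus the order $p$ of the pole is lower semicontinuous. It is bounded, so we may assume that it is constant on $\mathscr U$. If $p=0$ there is nothing to prove, and we assume $p\ge1$.

\smallskip\noindent\emph{Step 2. The pole is simple.}
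Let $A$ be the coefficient of $(k-\kappa)^{-p}$. It has finite rank and it is symmetric for the bilinear form $\int_Buv$. So
\[
A\psi=\sum_{i=1}^N\Big(\int_B\psi u_i\Big)u_i
\]
with linearly independent functions $u_i$. They solve $(\Delta+\kappa^2n)u_i=0$ in $B$, so they are nonzero almost everywhere. Let $\beta\in C_c^\infty(B_0)$ be real. A dot denotes the derivative at $s=0$ along $n+s\beta$. We have
\begin{equation}\label{deriv}
\dot R_n(k)=k^2R_n(k)\,\beta\,R_n(k).
\end{equation}
The left-hand side has a pole of order at most $p+1$, and the coefficient of $(k-\kappa)^{-p-1}$ is $p\dot\kappa A$. On the right-hand side, the coefficient of $(k-\kappa)^{-2p}$ is $\kappa^2A\beta A$.

If $p\ge2$, then $A\beta A=0$. This gives $\int\beta u_1^2=0$ for all $\beta$, which is impossible. So $p=1$ and $\dot\kappa A=\kappa^2A\beta A$, that is,
\begin{equation}\label{kdot}
\kappa^2\int_B\beta u_iu_j=\dot\kappa\,\delta_{ij}.
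\end{equation}
If $N\geq2$ we obtain $u_1u_2=0$ in $B_0$, which is also impossible. Hence $N=1$, and the resonance is simple. We write $u_n$ for its state.

\smallskip\noindent\emph{Step 3. The pole is excited.}
The set of $n\in\mathscr U$ where $R_n(k)(nf)$ has a nonzero residue at $\kappa(n)$ is open. Suppose that it is empty. Then $R_n(k)(nf)$ is holomorphic near $\kappa(n)$ for every $n\in\mathscr U$, and we denote by $v_n$ its value at $\kappa(n)$. By Cauchy's formula its derivative along $n+s\beta$ is holomorphic too. By \eqref{deriv}, this derivative is
\[
R_n(k)\big[\beta\big(f+k^2R_n(k)(nf)\big)\big].
\]
Its residue vanishes, so $\int\beta u_n(f+\kappa^2v_n)=0$ for all $\beta$. Since $u_n\neq0$ almost everywhere, we obtain
\begin{equation}\label{vanish}
f+\kappa(n)^2v_n=0\quad\text{in }B_0,\qquad\text{for all }n\in\mathscr U .
\end{equation}

Fix $n_*\in\mathscr U$. By \eqref{kdot} we can choose $\beta$ such that $\dot\kappa\ne0$ at $n_*$. Let $n=n_*+s\beta$ with $s\neq0$ small. Then $\kappa=\kappa(n)$ is not a resonance of $n_*$. We use the integral equation \eqref{LS} at $k=\kappa$. By \eqref{vanish} we have $(n-n_*)(f+\kappa^2v_n)=0$, so
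\[
v_n=G(\kappa)\big(nf+\kappa^2(n-1)v_n\big)=G(\kappa)\big(n_*f+\kappa^2(n_*-1)v_n\big).
\]
This means that $v_n=R_{n_*}(\kappa)(n_*f)$. Consequently
\[
f+k^2R_{n_*}(k)(n_*f)=0\quad\text{in }B_0
\]
for $k$ on a nonconstant curve, and so for all $k$ by analytic continuation. Taking $k=0$ we find $f=0$ in $B_0$. Then $R_{n_*}(k)(n_*f)=0$ in $B_0$ for all $k$. Lemma~\ref{lem:source} gives $f=0$, a contradiction.
\end{proof}

\subsection{Generic smooth indices}

Suppose that $n$ has no resonance on the circle $|k|=T$. Let $\E_T(n)$ be the span of the resonant states of the resonances with $|k|<T$. Let $\E_T(n,f)\subset\E_T(n)$ be the span of the coefficients of the singular parts of $R_n(k)(nf)$ at these resonances. By the residue theorem and polynomial interpolation, these finite dimensional spaces are spanned respectively by the vectors
\begin{equation}\label{moments}
\oint_{|k|=T}k^jR_n(k)\psi\,dk\quad(j\ge0,\ \psi\in L^2(B)),\qquad\oint_{|k|=T}k^jR_n(k)(nf)\,dk\quad(j\ge0).
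\end{equation}
Each of these vectors depends analytically on $n$, for the $L^\infty$ norm, with values in $H^2(B)$.

\begin{proof}[Proof of Theorem~\ref{th:generic}]
We apply Proposition~\ref{prop:pert} with $\mathscr O=\X$, $B_0=B$, any $f\neq0$ and $T=1,2,\dots$ It shows that all the resonances are simple on a residual set.

Let $(e_i)$ be a dense sequence in $H^2(B)$. Let $\mathscr V_{i,j}$ be the set of all indices, smooth or not, for which some finite linear combination of resonant states is at distance less than $1/j$ from $e_i$. By \eqref{moments}, the set $\mathscr V_{i,j}$ is open for the $L^\infty$ norm. So $\mathscr V_{i,j}\cap\X$ is open in $\X$. We show that it is dense.

Let $n\in\X$ and let $m\geq1$ be an integer. For $s<1$ close to $1$ and $\eta>0$ small, the index
\[
n'(x)=n(x/s)+\eta\,(1-|x|^2)_+^{m+1}
\]
belongs to $C^m(\R^d)$ and is as close to $n$ in $C^m$ as we wish. It has a radial layer, so $n'\in\mathscr V_{i,j}$ by Theorem~\ref{th:complete}. By a further dilation followed by a mollification, $n'$ is a limit in $C^m$ of elements of $\X$. Those which are close enough to $n'$ belong to $\mathscr V_{i,j}$. Since $m$ is arbitrary, $\mathscr V_{i,j}\cap\X$ is dense in $\X$.

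On the intersection of the sets $\mathscr V_{i,j}\cap\X$ the resonant states are complete.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

\subsection{Families of transmission eigenfunctions}

The next result makes no assumption on $n_1-n_2$. Its starting point, that inner products of waves can be computed from their boundary values, is familiar from the boundary control method.

\begin{proposition}\label{prop:rigid}
Let $n_1,n_2$ be indices. Let $k\mapsto w_1(k)$ and $k\mapsto w_2(k)$ be continuous from $(0,\infty)$ to $H^2(B)$, and assume that $(w_1(k),w_2(k))$ solves \eqref{itp} for every $k>0$. If the functions $w_1(k)$ span a dense subspace of $H^2(B)$, then $n_1=n_2$.
\end{proposition}

\begin{proof}
For $k,k'>0$ and $j=1,2$, Green's formula gives
\[
(k^2-k'^2)\int_Bn_jw_j(k)\overline{w_j(k')}=\int_S\Big(w_j(k)\,\partial_r\overline{w_j(k')}-\overline{w_j(k')}\,\partial_rw_j(k)\Big).
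\]
The right-hand side does not depend on $j$. Hence
\begin{equation}\label{gram}
\int_Bn_1w_1(k)\overline{w_1(k')}=\int_Bn_2w_2(k)\overline{w_2(k')}
\end{equation}
for $k\ne k'$, and by continuity also for $k=k'$.

Consider finite sums $\phi_j=\sum_ic_iw_j(k_i)$, with the same $c_i$ and $k_i$ for $j=1,2$. The functions $\phi_1$ and $\phi_2$ have the same Cauchy data on $S$. Moreover $(-\Delta+n_j)\phi_j=n_j\sum_ic_i(k_i^2+1)w_j(k_i)$. So \eqref{gram} gives
\begin{equation}\label{iso}
\int_Bn_1^{-1}|(-\Delta+n_1)\phi_1|^2=\int_Bn_2^{-1}|(-\Delta+n_2)\phi_2|^2 .
\end{equation}

Let $h\in H^{3/2}(S)$, and let $v_j\in H^2(B)$ solve $(-\Delta+n_j)v_j=0$ with $v_j=h$ on $S$. By assumption there is a sequence of sums $\phi_1$ which converges to $v_1$ in $H^2(B)$. By \eqref{iso}, the corresponding sums $\phi_2$ satisfy $(-\Delta+n_2)\phi_2\to0$ in $L^2(B)$. Their traces converge to $h$ in $H^{3/2}(S)$. By elliptic regularity, $\phi_2\to v_2$ in $H^2(B)$. Passing to the limit in $\partial_r\phi_1=\partial_r\phi_2$, we obtain $\partial_rv_1=\partial_rv_2$ on $S$.

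Thus $-\Delta+n_1$ and $-\Delta+n_2$ have the same Dirichlet-to-Neumann map. In dimension $d\geq3$, a bounded potential for which the Dirichlet problem is uniquely solvable is determined by this map \cite{SyU87,NSU88}. Hence $n_1=n_2$.
\end{proof}

\subsection{Proofs of the uniqueness theorems}\label{sub:proofs}

Let $P=-n^{-1}\Delta$, which is self-adjoint on $L^2(\R^d,n\,dx)$ with domain $H^2(\R^d)$. The solution of \eqref{wave} is $U=\partial_tV$, where
\[
V(t)=P^{-1/2}\sin(tP^{1/2})f .
\]
The function $V$ is continuous with values in $H^1(\R^d)$, it grows at most linearly, and $V(0)=0$. By definition, $\M(n,f)$ is the distribution $\partial_t(V_{|S})$ on $(0,\infty)\times S$. It is the usual trace of $U$ if $f\in H^1_0(B)$. It determines $V_{|S}$ for $t\ge0$. For $\Im k>0$ we have
\begin{equation}\label{laplace}
\int_0^\infty e^{ikt}V(t)\,dt=(P-k^2)^{-1}f=(-\Delta-k^2n)^{-1}(nf).
\end{equation}

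\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Write $(n_1,f_1)=(n,f)$, and assume that $\M(n_1,f_1)=\M(n_2,f_2)$. Let $u_j(k)=R_{n_j}(k)(n_jf_j)$. By \eqref{laplace}, for $\Im k>0$ the functions $u_1(k)$ and $u_2(k)$ have the same trace on $S$. Outside $B$ their extensions solve the same exterior Dirichlet problem in $H^2$, and $k^2\notin[0,\infty)$. So these extensions coincide. By analytic continuation,
\begin{equation}\label{H20}
u_1(k)-u_2(k)\in H^2_0(B)
\end{equation}
for every $k$ which is not a pole, and in particular for real $k$. Set
\[
w_j(k)=u_j(k)-u_j(-k).
\]
These functions are meromorphic in $\C$ and have no real pole. The sources cancel, so $(w_1(k),w_2(k))$ solves \eqref{itp} for all $k>0$.

Let $\ell$ be a continuous linear form on $H^2(B)$ which vanishes on $w_1(k)$ for all $k>0$. The meromorphic function $\ell(w_1(k))$ is then identically zero. For $\Im k<0$ the function $u_1(-k)$ is holomorphic. Hence $\ell$ vanishes on the coefficients of the singular parts of $u_1$. Since $f$ excites all the resonances, $\ell$ vanishes on all the resonant states of $n$, and $\ell=0$ by completeness. So the functions $w_1(k)$, $k>0$, span a dense subspace of $H^2(B)$. Proposition~\ref{prop:rigid} gives $n_1=n_2$.

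Now \eqref{H20} says that $R_n(k)(n(f_1-f_2))\in H^2_0(B)$ for $k>0$. Lemma~\ref{lem:source} gives $f_1=f_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
(i) We apply Proposition~\ref{prop:pert} with $\mathscr O=\X$ and $T=1,2,\dots$ On a residual subset of $\X$, the resonances are simple and \eqref{excite} holds. We intersect this set with the one of Theorem~\ref{th:generic} and apply Theorem~\ref{th:criterion}.

(ii) Let $n$ belong to the set of Theorem~\ref{th:generic}. Condition \eqref{excite} fails only on the union of the hyperplanes $\{f,\ \int_Bnfu_j=0\}$. For all other $f$, Theorem~\ref{th:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:as}]
Let $\mathscr O$ be the set of indices in $n_0+\Y$. Every $n\in\mathscr O$ has a radial layer, so its resonant states are complete. By Theorem~\ref{th:criterion}, the pair $(n,f)$ is determined by its measurement if $\E_T(n,f)=\E_T(n)$ for arbitrarily large $T$.

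Fix an integer $L$. Each point of $\mathscr O$ has a convex open neighborhood $\mathscr U$ on which $\mathcal D(k,n)$ has no zero on some fixed circle $|k|=T>L$. Countably many such neighborhoods cover $\mathscr O$. On $\mathscr U$ the dimension of $\E_T(n,f)$ is bounded by the number of zeros of $\mathcal D$ inside the circle. Let $N$ be its maximum. By Proposition~\ref{prop:pert}, we have $\E_T(n)=\E_T(n,f)$ on a dense subset of $\mathscr U$. The dimension of $\E_T(n)$ is lower semicontinuous by \eqref{moments}, so it is at most $N$ everywhere in $\mathscr U$.

Choose $N$ vectors of the second family in \eqref{moments} which are independent at some point of $\mathscr U$. Their Gram determinant $\Gamma(n)$ is real analytic on $\mathscr U$ and is not identically zero; we set $\Gamma=1$ if $N=0$. Where $\Gamma\neq0$, we have $\E_T(n,f)=\E_T(n)$. Letting $L$ vary, we see that the exceptional set is contained in countably many zero sets of such functions $\Gamma$.

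Each zero set is nowhere dense. Let $\mu$ be a Gaussian measure with support $\Y$. Its Cameron--Martin space is dense, and we choose in it a countable set of directions $e$ which is dense in $\Y$. At a zero of $\Gamma$ some derivative of $\Gamma$ is nonzero. So the zero set is covered by the countably many sets
\[
\{\partial_e^{j-1}\Gamma=0,\ \partial_e^{j}\Gamma\ne0\},\qquad j\ge1.
\]
Such a set meets each line of direction $e$ in a countable set. The conditional measures of $\mu$ on these lines have densities, so the set is $\mu$-negligible.
\end{proof}

\appendix

\section{Notation and standard facts on the resolvent}\label{app}

\subsection{Meromorphic continuation}

We refer to \cite[Chapters 3 and 4]{DZ19} for the facts recalled here. Since $d\ge3$ is odd, the free resolvent $R_0(k)=(-\Delta-k^2)^{-1}$ continues from $\Im k>0$ to an entire family of operators from $L^2_{\rm comp}$ to $H^2_{\rm loc}$. We denote by $G(k):L^2(B)\to H^2(B)$ its restriction to $B$. With $\est k=1+|k|$, we have
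\begin{equation}\label{free}
\|G(k)\|_{L^2\to H^2}\le C\est k\,e^{C\max(0,-\Im k)} .
\end{equation}
The kernel of $G(k)-G(-k)$ is
\begin{equation}\label{stone}
c_d\,k^{d-2}\int_Se^{ik(x-y)\cdot\xi}\,d\xi .
\end{equation}

For an index $n$, the operator $K(k)=k^2(n-1)G(k)$ is compact on $L^2(B)$, and $K(0)=0$. By the analytic Fredholm theorem,
\begin{equation}\label{LS}
R_n(k)=G(k)(I-K(k))^{-1}=G(k)\big(I+k^2(n-1)R_n(k)\big)
\end{equation}
is meromorphic, and its singular parts have finite rank. Its poles are the points where $I-K(k)$ is not invertible. It is symmetric for the bilinear form $\int_Buv$.

The function $u=R_n(k)\psi$ extends to $\R^d$ as $R_0(k)(I-K(k))^{-1}\psi$. This \emph{outgoing extension} solves $(-\Delta-k^2n)u=\psi$. For $k\ne0$ and $r\geq1$, its component along a spherical harmonic of degree $l$ is a multiple of $r^{1-d/2}H^{(1)}_{\nu}(kr)$, where $\nu=l+d/2-1$.

We use unique continuation in the following form. A solution of $\Delta u+Vu=0$ in a connected open set, with $V\in L^\infty$, is zero if it vanishes on a set of positive measure. This follows from strong unique continuation, see \cite{FG92}. Together with Rellich's uniqueness theorem, it shows that $R_n$ has no real pole. There is no pole with $\Im k>0$, because $P=-n^{-1}\Delta$ is self-adjoint and nonnegative. The spectral theorem for $P$ also gives, for $0<\alpha<\pi$ and $\psi\in L^2(B)$,
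\begin{equation}\label{physical}
\sup_{\tau\ge1}\|R_n(\tau e^{i\alpha})\|_{L^2\to H^2}<\infty,\qquad\lim_{\tau\to+\infty}\|R_n(i\tau)\psi\|_{H^2(B)}=0 .
\end{equation}

\subsection{Order of growth}

We only need the resolvent to have finite order. The proof is a crude version of the usual determinant estimate, see \cite{Zw89,DZ19}.

\begin{lemma}\label{lem:det}
The function $\mathcal D(k,n)=\det(I-K(k)^d)$ is entire in $k$ and analytic in $n\in L^\infty(B)$, and $\mathcal D(0,n)=1$. The product $\mathcal D(k,n)R_n(k)$ is also entire in $k$ and analytic in $n$. For fixed $n$,
\[
|\mathcal D(k,n)|+\|\mathcal D(k,n)R_n(k)\|_{L^2\to H^2}\le C\exp(C|k|^{d^2}).
\]
\end{lemma}

\begin{proof}
We denote singular values by $s_j$. Those of the embedding $H^2(B)\to L^2(B)$ are $O(j^{-2/d})$. So $K(k)^d$ is analytic with values in the trace class. For a trace class operator $A$, the expression $\det(I-A)(I-A)^{-1}$ is entire in $A$. Its norm and $|\det(I-A)|$ are at most $\prod_j(1+s_j(A))$, see \cite[Chapters IV and V]{GK69}. By Horn's inequality,
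\[
\prod_j\big(1+s_j(K^d)\big)\le\prod_j\big(1+s_j(K)^d\big).
\]
Since $(I-K)^{-1}=(I+K+\dots+K^{d-1})(I-K^d)^{-1}$, it remains to bound the last product.

By \eqref{free}, we have $s_j(K(k))\le Ce^{C|k|}$ for all $j$ and $k$. If $\Im k\ge0$, we also have $s_j(K(k))\le C\est k^3j^{-2/d}$. If $\Im k<0$, we write $G(k)=G(-k)+(G(k)-G(-k))$, and we replace the exponential in \eqref{stone} by its Taylor polynomial of degree $L$. This gives an operator of rank at most $(L+1)^d$. For $L\ge C\est k$ the error has norm at most $C\est k^{d-2}2^{-L}$. In both cases we obtain
\[
s_j(K(k))\le C\est k^{d}j^{-2/d}\qquad\text{for }j\ge C\est k^d .
\]
Therefore
\[
\sum_j\log\big(1+s_j(K(k))^d\big)\le C\est k^{d+1}+C\est k^{d^2}\sum_jj^{-2}\le C\est k^{d^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag65} S. Agmon, Lectures on elliptic boundary value problems. Van Nostrand, 1965.

\bibitem{CV26} F. Cakoni, M. S. Vogelius, Transmission eigenvalues and non-scattering. arXiv:2602.06250.

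\bibitem{CPV01} F. Cardoso, G. Popov, G. Vodev, Asymptotics of the number of resonances in the transmission problem. Comm. Partial Differential Equations \textbf{26} (2001) 1811--1859.

\bibitem{CH05} T. Christiansen, P. D. Hislop, The resonance counting function for Schr\"odinger operators with generic potentials. Math. Res. Lett. \textbf{12} (2005) 821--826.

\bibitem{DZ19} S. Dyatlov, M. Zworski, Mathematical theory of scattering resonances. Graduate Studies in Mathematics \textbf{200}, American Mathematical Society, 2019.

\bibitem{Fe25} A. Feizmohammadi, Reconstruction of 1D evolution equations and their initial data from one passive measurement. SIAM J. Math. Anal. (2025).

\bibitem{FK25} A. Feizmohammadi, K. Krupchyk, Inverse spectral problems with sparse data and applications to passive imaging on manifolds. Preprint, 2025.

\bibitem{FG92} D. G. de Figueiredo, J.-P. Gossez, Strict monotonicity of eigenvalues and unique continuation. Comm. Partial Differential Equations \textbf{17} (1992) 339--346.

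\bibitem{FH13} D. Finch, K. S. Hickmann, Transmission eigenvalues and thermoacoustic tomography. Inverse Problems \textbf{29} (2013) 104016.

\bibitem{GK69} I. C. Gohberg, M. G. Kre\u{\i}n, Introduction to the theory of linear nonselfadjoint operators. American Mathematical Society, 1969.

\bibitem{KL25} Y. Kian, H. Liu, Uniqueness and stability in determining the wave equation from a single passive boundary measurement. Preprint, 2025.

\bibitem{KU25} Y. Kian, G. Uhlmann, Determination of the sound speed and an initial source in photoacoustic tomography. Trans. Amer. Math. Soc. (2025).

\bibitem{KZ95} F. Klopp, M. Zworski, Generic simplicity of resonances. Helv. Phys. Acta \textbf{68} (1995) 531--538.

\bibitem{KM20} C. Knox, A. Moradifam, Determining both the source of a wave and its speed in a medium from boundary measurements. Inverse Problems \textbf{36} (2020) 025002.

\bibitem{LLP99} K. M. Lee, P. T. Leung, K. M. Pang, Dyadic formulation of morphology-dependent resonances. I. Completeness relation. J. Opt. Soc. Amer. B \textbf{16} (1999) 1409--1417.

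\bibitem{LLY94} P. T. Leung, S. Y. Liu, K. Young, Completeness and orthogonality of quasinormal modes in leaky optical cavities. Phys. Rev. A \textbf{49} (1994) 3057--3067.

\bibitem{LU15} H. Liu, G. Uhlmann, Determining both sound speed and internal source in thermo- and photo-acoustic tomography. Inverse Problems \textbf{31} (2015) 105005.

\bibitem{NSU88} A. Nachman, J. Sylvester, G. Uhlmann, An $n$-dimensional Borg--Levinson theorem. Comm. Math. Phys. \textbf{115} (1988) 595--605.

\bibitem{NN21} H.-M. Nguyen, Q.-H. Nguyen, The Weyl law of transmission eigenvalues and the completeness of generalized transmission eigenfunctions. J. Funct. Anal. \textbf{281} (2021) 109146.

\bibitem{Ro13} L. Robbiano, Spectral analysis of the interior transmission eigenvalue problem. Inverse Problems \textbf{29} (2013) 104001. Preprint title: Spectral analysis on interior transmission eigenvalues.

\bibitem{SU09} P. Stefanov, G. Uhlmann, Thermoacoustic tomography with variable sound speed. Inverse Problems \textbf{25} (2009) 075011.

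\bibitem{SU13a} P. Stefanov, G. Uhlmann, Recovery of a source term or a speed with one measurement and applications. Trans. Amer. Math. Soc. \textbf{365} (2013) 5737--5758.

\bibitem{SU13b} P. Stefanov, G. Uhlmann, Instability of the linearized problem in multiwave tomography of recovery both the source and the speed. Inverse Probl. Imaging \textbf{7} (2013) 1367--1377.

\bibitem{Sy12} J. Sylvester, Discreteness of transmission eigenvalues via upper triangular compact operators. SIAM J. Math. Anal. \textbf{44} (2012) 341--354.

\bibitem{SyU87} J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem. Ann. of Math. \textbf{125} (1987) 153--169.

\bibitem{Vo18} G. Vodev, High-frequency approximation of the interior Dirichlet-to-Neumann map and applications to the transmission eigenvalues. Anal. PDE \textbf{11} (2018) 213--236.

\bibitem{Zw89} M. Zworski, Sharp polynomial bounds on the number of scattering poles. Duke Math. J. \textbf{59} (1989) 311--323.

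\end{thebibliography}

\end{document}
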